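\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
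\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\oD}{\overline D}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Proper direct images in analytic geometry over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the higher direct images of a coherent sheaf under a proper morphism of Berkovich analytic spaces over $\Z$ are coherent. The same proof applies over rings of integers of number fields, hybrid fields and complete discrete valuation rings. We then compare the direct images with the cohomology of the fibres. The consequences include semicontinuity across Archimedean and non-Archimedean fibres, finite generation of the coherent cohomology of compact analytic spaces over $\Z$, and projectivity of the universal Mumford curve.
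\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article, we extend the direct image theorem of Grauert and Kiehl to analytic spaces over $\Z$, and use it to prove base change and semicontinuity for coherent cohomology. Throughout, $A$ denotes one of the following Banach rings:
\begin{itemize}
\item the ring of integers of a number field, normed by the maximum of its Archimedean absolute values;
\item a hybrid field, such as $\C$ with the maximum of the usual and the trivial absolute value;
\item a complete discrete valuation ring, or a complete valued field.
\end{itemize}

Analytic spaces over such rings were defined by Berkovich \cite{Ber}. A space over $\Z$ has complex analytic fibres, $p$-adic fibres for every prime $p$, and fibres over the trivially valued fields $\Q$ and $\mathbb F_p$. Poineau \cite{Poi10,Poi13} developed the local theory, including the coherence of the structure sheaf. Lemanissier and Poineau \cite{LP} constructed the category of these spaces, proved Theorems A and B for overconvergent affinoids, and showed that direct images under \emph{finite} morphisms preserve coherence.

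For \emph{proper} morphisms, coherence is due to Grauert \cite{Gra} over $\C$, and to Kiehl \cite{Kie} and Berkovich \cite[Proposition 3.3.5]{Ber} over a non-Archimedean field. To our knowledge it has remained open over $\Z$ and over hybrid fields. It cannot be reduced to comparison theorems for algebraic varieties such as those of \cite{Poi25}, because there are compact analytic spaces over $\Z$ whose complex fibre is not algebraic (Example \ref{ex:Kato}). Our main result is the following.

\begin{theorem*}
Let $f\colon X\to Y$ be a proper morphism of $A$-analytic spaces and $\cF$ a coherent sheaf on $X$. Then $R^qf_*\cF$ is coherent for every $q\ge0$.
\end{theorem*}

Since Cartan and Serre \cite{CaS}, the usual way to prove such a statement is to compare the \v Cech complexes of two nested covers. The restriction map between them is a trace-class quasi-isomorphism, and Banach's open mapping theorem allows one to invert it with estimates. Those estimates come from rescaling by a topologically nilpotent unit. No such unit exists near a trivially valued point. Over a field one can adjoin one by extending scalars, but a neighbourhood of the central point of $\cM(\Z)$ is not a space over any valued field.

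We obtain the estimates from Theorem B instead. A trace-class map between rings of power series is given by a kernel, which is an analytic function of two sets of variables. Lifting the map along the restriction therefore amounts to lifting a single cochain on the product of $X$ with a polydisc. Theorem B provides the lift, and the convergence of the resulting series is the estimate we need.

We then turn to the fibres. The fibre $X_y$ is an analytic space over the completed residue field $\cH(y)$. As $y$ moves in a connected space, this field may change its characteristic, or pass from Archimedean to non-Archimedean.

\begin{theorem*}
Let $f\colon X\to Y$ be proper, and let $\cF$ be coherent and flat over $Y$. Then $Rf_*\cF$ is a perfect complex, and for every $y\in Y$ we have
\[(Rf_*\cF)_y\otimes^{\mathbb L}_{\cO_{Y,y}}\cH(y)\simeq R\Gamma(X_y,\cF_{X_y}).\]
In particular, $\dim_{\cH(y)}H^q(X_y,\cF_{X_y})$ is upper semicontinuous in $y$ for the analytic Zariski topology, and the Euler characteristic is locally constant.
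\end{theorem*}

Finally, we give three applications. The last concerns the universal Mumford curve $\cC_g\to\mathcal S_g$, which Poineau and Turchetti \cite{PT} constructed as a proper morphism of analytic spaces over $\Z$.

\begin{theorem*}
\leavevmode
\begin{enumerate}
\item Let $\cF$ be a coherent sheaf on a compact Hausdorff $\Z$-analytic space $X$. Then $H^q(X,\cF)$ is a finitely generated abelian group. Its rank is the dimension of the corresponding cohomology group on the complex fibre, and also on every $p$-adic fibre.
\item If the complex fibre and one $p$-adic fibre of such an $X$ are smooth, then the Fr\"olicher spectral sequence of the complex fibre degenerates at $E_1$.
\item For $g\ge2$, the tricanonical map is a closed immersion of $\cC_g$ into a projective bundle over $\mathcal S_g$.
\end{enumerate}
\end{theorem*}

\subsection*{Relation to other proofs of the direct image theorem}

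Several ingredients below come from the theory over a field. The atlases and systems of sheaves in Section \ref{sec:direct} are those of Forster and Knorr \cite{FK}, and the descending induction in Proposition \ref{prop:parametrix} is modelled on theirs. Nuclear perturbations of complexes were used by Kiehl and Verdier \cite{KV} and, in a bornological setting, by Houzel \cite{Hou}. The finiteness of the cone of $1-u$ for a trace-class map $u$ is central to the condensed proof of Clausen and Scholze \cite{CS}; see \cite[Appendix A]{LH} for a version over Tate rings. Base change over a non-Archimedean field is treated by Daylies \cite{Day}. What is different here is the construction of the homotopy inverse from coherent cohomology with parameters. This step needs neither a ground field nor a topology on the modules of sections.

\section{Analytic geometry over a Banach ring - generalities}\label{sec:general}

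In this section, we collect the foundational results that we use, and establish two flatness statements.

\subsection{Recollections}

We write $\A^m$ for the analytic affine space over $A$, so that $\A^0=\cM(A)$. It is locally compact and Hausdorff. For a compact set $V\subset\A^m$, let $\cB(V)$ be the Banach ring of uniform limits of rational functions without poles on $V$, with the supremum norm. Then $\cO_b=\varinjlim_V\cB(V)$, where $V$ runs through the compact neighbourhoods of $b$.

Analytic spaces and their morphisms are those of \cite{LP}. Thus an analytic space is locally a closed subspace of an open subset of some $\A^m$. Over a non-Archimedean field these are the spaces without boundary. The maximal ideal $\fm_x\subset\cO_x$ consists of the germs vanishing at $x$, and the residue field $\kappa(x)$ is dense in $\cH(x)$. Sections and cohomology over a subset are those of the topological restriction of the sheaf. A section over a compact set is therefore a germ along it.

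A morphism is \emph{proper} if the underlying continuous map is separated and universally closed. If the target is Hausdorff, this means that the source is Hausdorff and that preimages of compact sets are compact.

For a subset $V$ of an analytic space $Y$ and a polyradius $R\in\R_{>0}^n$, we denote by $D_V(R)$ and $\oD_V(R)$ the open and closed polydiscs over $V$ in $Y\times\A^n$. A \emph{Laurent domain} is a subset of $\A^m$ defined by finitely many inequalities $|P_i|\le p_i$ and $|Q_j|\ge q_j$, where the $P_i,Q_j$ are polynomials, $p_i,q_j>0$, and the coordinates are among the $P_i$.

\begin{theorem}[Poineau \cite{Poi13}, Lemanissier--Poineau \cite{LP}]\label{thm:found}
\leavevmode
\begin{enumerate}
\item\label{it:coh} The structure sheaf of an analytic space is coherent and its local rings are Noetherian. The local rings of $\A^m$ are regular.
\item Morphisms $X\to\A^n$ correspond to $n$-tuples of functions on $X$. Fibre products exist and are given in charts by the usual equations. The fibre $X_y$ of $f\colon X\to Y$ is an $\cH(y)$-analytic space with underlying space $f^{-1}(y)$.
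\item\label{it:weier} \textup{(Weierstrass division.)} Let $x\in\A^{m+1}$ be a rigid point of the fibre over $b\in\A^m$, and let $T$ be the last coordinate. If $G\in\cO_x$ has non-zero germ on the fibre, then $\cO_x/(G)$ is generated as an $\cO_b$-module by finitely many powers of $T$.
\item\label{it:closed} \textup{(Ideals are closed.)} Suppose that analytic functions $g_k$ converge uniformly to an analytic function $g$ on a neighbourhood of $x\in\A^m$. If the germs of the $g_k$ lie in an ideal of $\cO_x$, then so does the germ of $g$.
\item\label{it:AB} \textup{(Theorems A and B.)} A coherent sheaf defined near a Laurent domain $V$ is generated along $V$ by finitely many sections over $V$, and has no higher cohomology on $V$.
\item\label{it:null} \textup{(Nullstellensatz.)} On a reduced space, a function vanishing at every point is zero.
\end{enumerate}
\end{theorem}

Here \ref{it:weier} is \cite[Th\'eor\`eme 8.3]{Poi13}, applied over $\cB(V)$ for a rational neighbourhood $V$ of $b$. For \ref{it:closed} and \ref{it:AB}, see Chapters 3 and 8 of \cite{LP}.

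\subsection{Relative polydiscs}

Let $b\in\A^m$. By compactness, every neighbourhood of $\oD_b(R)$ in $\A^{m+n}$ contains a Laurent domain $\oD_V(\lambda R)$, with $V$ a neighbourhood of $b$ and $\lambda>1$. Passing to the colimit, we see that Theorems A and B hold on $\oD_b(R)$. In particular, $\Gamma(\oD_b(R),-)$ is exact on coherent sheaves.

For a Banach ring $B$, let $B\gen R$ be the Banach ring of series $\sum_\alpha g_\alpha T^\alpha$ with $\sum_\alpha\norm{g_\alpha}R^\alpha<\infty$. The next lemma is in \cite{Poi13} for one variable, and we repeat the argument for several.

\begin{lemma}\label{lem:series}
The natural map
\[\varinjlim_{V,\ \lambda>1}\cB(V)\gen{\lambda R}\longrightarrow\Gamma(\oD_b(R),\cO)\]
is an isomorphism, where $V$ runs through the compact neighbourhoods of $b$.
\end{lemma}

\begin{proof}
Injectivity is checked on the fibres. Let $g$ be analytic near $\oD_V(\lambda R)$ and bounded by $C$ on it. On the fibre over $z\in V$ we have $g=\sum g_\alpha(z)T^\alpha$, and the Cauchy inequalities over $\cH(z)$ give $|g_\alpha(z)|(\lambda R)^\alpha\le C$.

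The sets $\oD_W(\delta R)$, for small $\delta>0$ and compact neighbourhoods $W\subset V$ of $b$, form a neighbourhood basis of the origin of the fibre over $b$. On one of them, $g$ is a uniform limit of rational functions without poles. The Taylor coefficients of these at $T=0$ are rational functions without poles on $W$. By the Cauchy inequalities they converge uniformly to the $g_\alpha$. Hence every $g_\alpha$ lies in $\cB(W)$, and $g\in\cB(W)\gen{\lambda'R}$ for $1<\lambda'<\lambda$.
\end{proof}

\subsection{Flatness}

The following lemma is due to Berger \cite{Bg}. We include a proof which covers all our base rings at once.

\begin{lemma}\label{lem:flatproj}
For every analytic space $Y$, the projection $Y\times\A^n\to Y$ is flat.
\end{lemma}

\begin{proof}
Flatness survives division by an ideal of the base, so we may take $Y=\A^m$. Fix $b\in\A^m$ and $R$, and put $S=\Gamma(\oD_b(R),\cO)$.

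For any ideal $\fb\subset\cO_b$, the map $S/\fb S\to(\cO_b/\fb)[[T]]$ is injective. Indeed, suppose that all coefficients of $g\in S$ lie in $\fb$. Applying Theorem \ref{thm:found}\ref{it:closed} to the partial sums shows that $g$ is a section of the coherent ideal $\fb\cO$. Then $g\in\fb S$ by Theorem B.

It follows that a regular system of parameters of $\cO_b$ is a regular sequence on $S$. By Theorem B, its higher Koszul homology sheaves on $\oD_b(R)$ have no non-zero sections, and by Theorem A they vanish. Thus $\Tor_1^{\cO_b}(\kappa(b),\cO_x)=0$ for all $x\in\oD_b(R)$. We conclude by the local criterion for flatness \cite[Theorem 22.3]{Mat}.
\end{proof}

The rest of this section concerns restriction to a fibre, and is not used until Section \ref{sec:base}. Closely related results appear in \cite{LP,Bg}, and we do not claim novelty for it.

\begin{lemma}\label{lem:line}
Let $x\in\A^{m+1}$ lie over $b\in\A^m$. Then
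\[\theta_x\colon\cO_x/\fm_b\cO_x\longrightarrow\cO_{\A^1_{\cH(b)},x}\]
is injective. Its source is either a field, or a discrete valuation ring uniformised by a monic polynomial in $\cO_b[T]$.
\end{lemma}

\begin{proof}
The target is a discrete valuation ring if $x$ is rigid in the fibre, and a field otherwise. Call $x$ \emph{algebraic} if $T(x)$ is algebraic over $\kappa(b)$.

Suppose that $x$ is algebraic, and let $P\in\cO_b[T]$ be a monic lift of the minimal polynomial. By Weierstrass division, $\cO_x/(\fm_b,P)$ is a quotient of the field $\kappa(b)[T]/(P)$. So $P$ generates the maximal ideal of the Noetherian local ring $\cO_x/\fm_b\cO_x$. No power of $\theta_x(P)$ is zero, and both claims follow.

Now suppose that $x$ is not algebraic. Then every $G\in\fm_x$ has zero germ on the fibre. For otherwise $x$ would be rigid, and Weierstrass division would make $\kappa(x)$ finite over $\kappa(b)$. We must prove that $\fm_x=\fm_b\cO_x$.

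Assume first that $\cH(b)$ is non-trivially valued, and let $g\in\fm_x\setminus\fm_b\cO_x$. The ideal $(\fm_b\cO:g)$ is coherent near $x$, and its stalk at $x$ lies in $\fm_x$. Hence $g$ and a finite set of local generators of this ideal vanish on an open neighbourhood of $x$ in the fibre. At each point $z$ of that neighbourhood, $g$ is a non-zero element of $\ker\theta_z$. This contradicts the algebraic case, since the algebraic points are dense in the fibre.

Assume finally that $\cH(b)$ is trivially valued. Take a new coordinate $S$, and let $b'$ be the unique point over $b$ with $|S(b')|=1/2$. By the description of functions on annuli in \cite[Rappels]{Poi13}, each germ at $b'$ is a Laurent series $\sum g_kS^k$, with coefficients in some $\cB(V)$, converging uniformly near $b'$. It vanishes at $b'$ only if every $g_k$ lies in $\fm_b$. So $\fm_{b'}=\fm_b\cO_{b'}$ by Theorem \ref{thm:found}\ref{it:closed}.

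Choose $x'\in\A^{m+2}$ over both $x$ and $b'$. Any $g\in\fm_x$ vanishes near $x'$ on the fibre over $b'$. As $\cH(b')$ is non-trivially valued, the cases already treated give $g\in\fm_{b'}\cO_{x'}=\fm_b\cO_{x'}$. The map $\cO_x\to\cO_{x'}$ is faithfully flat by Lemma \ref{lem:flatproj}, so $g\in\fm_b\cO_x$.
\end{proof}

\begin{proposition}\label{prop:flatfibre}
Let $x\in\A^{m+n}$ lie over $b\in\A^m$. Then $\cO_x/\fm_b\cO_x\to\cO_{\A^n_{\cH(b)},x}$ is flat.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$ the map is a field extension. Let $x'\in\A^{m+n-1}$ be the image of $x$. Write $B\to C$ for the map in question, and $B'\to C'$ for the corresponding map at $x'$. The maps $B'\to C'\to C$ are flat, by induction and by Lemma \ref{lem:flatproj} over $\cH(b)$. By the fibrewise criterion \cite[Tag 00MP]{Stacks}, it suffices to show that $C/\fm_{x'}C$ is flat over $B/\fm_{x'}B=\cO_x/\fm_{x'}\cO_x$.

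By Lemma \ref{lem:line}, we need only check that a monic $P\in\cO_{x'}[T]$ is a non-zero-divisor in $C/\fm_{x'}C$. This ring is flat over the local ring $C'/\fm_{x'}C'$. By Lemma \ref{lem:line} over $\cH(b)$, its closed fibre embeds in the domain $\cO_{\A^1_{\cH(x')},x}$, where $P\ne0$. The claim follows from \cite[Corollary to Theorem 22.5]{Mat}.
\end{proof}

\section{Trace-class maps and Fredholm complexes}\label{sec:fredholm}

In this section, we isolate the functional analysis in the proof. Fix an open set $U\subset\A^m$, a closed subspace $Y\subset U$ whose ideal $\fa$ is generated by finitely many functions on $U$, and a point $y\in Y$. The letter $V$ denotes a compact neighbourhood of $y$ in $U$.

\subsection{Germs of bounded matrices}

A \emph{weighted set} is a set $\Lambda$ with a function $w\colon\Lambda\to\R_{>0}$. For a Banach ring $B$, let $\ell^1(\Lambda,B)$ be the module of families $(g_\alpha)$ with $\sum\norm{g_\alpha}w(\alpha)<\infty$. Let $\Mat_B(\Lambda,\Lambda')$ be the module of matrices $\varphi=(\varphi_{\beta\alpha})$ over $B$ such that
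\[\norm\varphi=\sup_{\alpha\in\Lambda}\ w(\alpha)^{-1}\sum_{\beta\in\Lambda'}\norm{\varphi_{\beta\alpha}}\,w(\beta)<\infty.\]
Such a matrix defines a map $\ell^1(\Lambda,B)\to\ell^1(\Lambda',B)$. The norm is complete and submultiplicative under composition. A contractive ring homomorphism may be applied to the entries, and this respects composition.

\begin{definition}
We denote by $\bM$ the category whose objects are weighted sets and whose morphisms are
\[\Hom(\Lambda,\Lambda')=\Bigl(\varinjlim_V\Mat_{\cB(V)}(\Lambda,\Lambda')\Bigr)\otimes_{\cO_{U,y}}\cO_{Y,y}.\]
It is additive, with direct sums given by disjoint unions.
\end{definition}

Let $\cE_U(\Lambda)$ be the sheaf on $U$ of families of analytic functions $(g_\alpha)$ such that each point has a compact neighbourhood $W$ with $(g_\alpha|_W)\in\ell^1(\Lambda,\cB(W))$. We regard
\[\cE(\Lambda)=\cE_U(\Lambda)/\fa\,\cE_U(\Lambda)\]
as an $\cO_Y$-module. A morphism in $\bM$ acts on these sheaves near $y$, and two representatives act in the same way on a smaller neighbourhood. Thus $\cE$ is an additive functor from $\bM$ to the abelian category of germs of $\cO_Y$-modules around $y$. An object of the latter category is a sheaf on some open neighbourhood of $y$, and morphisms are taken up to shrinking. If $\Lambda$ is finite, then $\cE(\Lambda)$ is free of finite rank.

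For a polyradius $R\in\R^n_{>0}$, let $\gen R$ be the set $\N^n$ with weight $\alpha\mapsto R^\alpha$. Then $\ell^1(\gen R,B)=B\gen R$. For $R\le R'$, the identity matrix defines the \emph{restriction} $\iota\colon\gen{R'}\to\gen R$.

\subsection{Kernels}

Over any Banach ring, restriction to a strictly smaller polydisc is trace-class, and it factors into further trace-class maps through the intermediate radii; see \cite{BK} and \cite[Section 6]{KM}. We need the following explicit form of this fact.

\begin{lemma}\label{lem:kernel}
Let $R\in\R^n_{>0}$ and $\rho\in\R^k_{>0}$. The assignment $\varphi\mapsto\varphi^\sharp=\sum_{\alpha,\beta}\varphi_{\beta\alpha}T^\beta S^\alpha$ induces an isomorphism
\[\varinjlim_{\lambda\downarrow1}\Hom\bigl(\gen{(\lambda\rho)^{-1}},\gen{\lambda R}\bigr)\cong\Gamma\bigl(\oD_y(R,\rho),\cO_{Y\times\A^{n+k}}\bigr),\]
where the transition maps are given by composing with restrictions.
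\end{lemma}

\begin{proof}
Let $\varphi$ have entries in $\cB(V)$. Write $\norm\varphi_\lambda$ for its norm as a matrix from $\gen{(\lambda\rho)^{-1}}$ to $\gen{\lambda R}$, and $\norm{\varphi^\sharp}_\lambda$ for the norm in $\cB(V)\gen{\lambda R,\lambda\rho}$. These are respectively the supremum and the sum over $\alpha$ of $(\lambda\rho)^\alpha\sum_\beta\norm{\varphi_{\beta\alpha}}(\lambda R)^\beta$. Hence for $1<\mu<\lambda$ we have
\[\norm\varphi_\mu\le\norm{\varphi^\sharp}_\mu\le(1-\mu/\lambda)^{-k}\norm\varphi_\lambda.\]
Together with Lemma \ref{lem:series}, this proves the claim for $Y=U$. In general we divide both sides by $\fa$, using Theorem B on the right.
\end{proof}

\subsection{Scales of complexes}

Fix real numbers $0<s<t<r<1$.

\begin{definition}
A \emph{scale} is a family $P=(P_\tau)_{0<\tau\le1}$ of bounded cochain complexes in $\bM$ such that
\[P^q_\tau=\gen{\tau R_{q,1}}\oplus\dots\oplus\gen{\tau R_{q,k_q}}\]
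for polyradii $R_{q,j}$ independent of $\tau$, and such that the restrictions $\iota\colon P_{\tau'}\to P_\tau$ for $\tau\le\tau'$ are chain maps. For $\tau<1$ and a polyradius $\rho$, we define a complex of abelian groups by
\[P(\tau,\rho)=\varinjlim_{\lambda\downarrow1}\Hom\bigl(\gen{(\lambda\rho)^{-1}},P_{\lambda\tau}\bigr).\]
We call $P$ \emph{stationary} if $H^q(P(r,\rho))\to H^q(P(s,\rho))$ is bijective for all $q\ge-1$ and all polyradii $\rho$.
\end{definition}

\begin{proposition}\label{prop:parametrix}
Let $P$ be a stationary scale. Then for $q\ge-1$ there are morphisms $\sigma^q\colon P^q_t\to P^q_r$ and $h^q\colon P^q_t\to P^{q-1}_s$ in $\bM$ such that
\begin{equation}\label{eq:parametrix}
d\sigma^q=\sigma^{q+1}d,\qquad\iota=\iota\sigma^q+dh^q+h^{q+1}d\colon P^q_t\to P^q_s.
\end{equation}
\end{proposition}

\begin{proof}
For $\tau\in\{s,r\}$ put
\[E^{q,k}(\tau)=\varinjlim_{\lambda\downarrow1}\Hom(P^q_{t/\lambda},P^k_{\lambda\tau}).\]
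We may compose with $d$ on either side. For fixed $q$, the complex $E^{q,\bullet}(\tau)$ is the direct sum of the $P(\tau,(tR_{q,j})^{-1})$. So $E^{q,\bullet}(r)\to E^{q,\bullet}(s)$ is bijective on cohomology in degrees $\ge-1$. Since $s<t$, restriction defines an element $\iota\in E^{q,q}(s)$.

We solve \eqref{eq:parametrix} with $\sigma^q\in E^{q,q}(r)$ and $h^q\in E^{q,q-1}(s)$, by descending induction. For large $q$ everything is zero. Let $q\ge-1$, and suppose that the equations hold in all degrees above $q$. Then
\[d(\sigma^{q+1}d)=\sigma^{q+2}dd=0,\qquad d(\iota-h^{q+1}d)=(\iota-dh^{q+1})d=\iota\sigma^{q+1}d.\]
Thus $\sigma^{q+1}d$ is a cocycle of $E^{q,\bullet}(r)$ whose restriction is a coboundary. By injectivity on $H^{q+1}$, it equals $d\sigma'$ for some $\sigma'\in E^{q,q}(r)$. Now $\iota-h^{q+1}d-\iota\sigma'$ is a cocycle in $E^{q,q}(s)$. By surjectivity on $H^q$, it equals $\iota\sigma''+dh^q$ for some $h^q$ and some $\sigma''$ with $d\sigma''=0$. We take $\sigma^q=\sigma'+\sigma''$.

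Finally, we compose with the restrictions $P_t\to P_{t/\lambda}$ and $P_{\lambda\tau}\to P_\tau$.
\end{proof}

Let $P_t^{\ge-1}$ be the subcomplex of terms of degree at least $-1$. Then $u=\iota\sigma$ is a chain endomorphism of $P_t^{\ge-1}$. We set
\[K=\mathrm{Cone}\bigl(1-u\colon P_t^{\ge-1}\to P_t^{\ge-1}\bigr).\]

\begin{lemma}\label{lem:finite}
The complex $K$ is homotopy equivalent in $\bM$ to a bounded complex of finite weighted sets.
\end{lemma}

\begin{proof}
Represent the finitely many $\sigma^q$ by matrices over some $\cB(V)$. Choose $M$ with $(t/r)^M\norm{\sigma^q}<1$ for all $q$. Write $P^q_t=F^q\oplus G^q$, where $G^q$ consists of the multi-indices with $|\alpha|\ge M$, so that $F^q$ is finite. The composite $P^q_r\to P^q_t\to G^q$ has norm at most $(t/r)^M$. Hence the component $G^q\to G^q$ of $1-u$ is invertible, by the Neumann series.

This component is an entry of the differential $K^{q-1}\to K^q$, where $K^q=P^{q+1}_t\oplus P^q_t$ and terms of $P_t$ of degree below $-1$ are omitted. In any additive category, an invertible entry of a differential can be cancelled by row and column operations. Up to homotopy equivalence this deletes its source and target, and it leaves the remaining entries of the other differentials unchanged. The sources and targets of our entries are pairwise distinct summands, and the entries lie in distinct differentials. So we may cancel them in turn, and we are left with the terms $F^{q+1}\oplus F^q$.
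\end{proof}

\begin{definition}
A \emph{realisation} of $P$ consists of an additive functor $\Phi$ from $\bM$ to an abelian category and, for each $q\ge0$, an object $H^q$ with morphisms
\[H^q(\Phi P_r)\xrightarrow{a}H^q\xrightarrow{i}H^q(\Phi P_t),\qquad H^q(\Phi P_s)\xrightarrow{b}H^q\]
such that $ia=\iota$ and $b\iota i=1$.
\end{definition}

\begin{proposition}\label{prop:ses}
Let $P$ be a stationary scale, and let $K$ be as above. Every realisation of $P$ gives exact sequences
\[0\to H^q\to H^q(\Phi K)\to H^{q+1}\to0\qquad(q\ge0).\]
They are natural for transformations $\Phi_1\to\Phi_2$ together with maps $H_1^q\to H_2^q$ commuting with $i$ and $b$.
\end{proposition}

\begin{proof}
Truncation does not affect cohomology in degrees $q\ge0$. Put $p=b\iota\colon H^q(\Phi P_t)\to H^q$, so that $pi=1$. On cohomology we have $u=ia\sigma$, and the homotopy in \eqref{eq:parametrix} gives $p=pu=a\sigma$. Hence $u=ip$ is the projector onto the direct summand $i(H^q)$. So $i$ identifies $H^q$ with the kernel of $1-u$, and $p$ identifies the cokernel with $H^q$. Now use the long exact sequence of the cone.
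\end{proof}

\section{A direct image theorem}\label{sec:direct}

The purpose of this section is to prove our main result.

\begin{theorem}\label{thm:main}
Let $f\colon X\to Y$ be a proper morphism of $A$-analytic spaces and $\cF$ a coherent sheaf on $X$. Then $R^qf_*\cF$ is coherent for every $q\ge0$. Locally on $Y$, it vanishes for large $q$.
\end{theorem}

The statement is local on $Y$. We therefore take $y\in Y\subset U\subset\A^m$ as in Section \ref{sec:fredholm}, and shrink $U$ around $y$ whenever convenient. We attach a stationary scale to $\cF$ by the method of Forster and Knorr \cite{FK}.

\subsection{Atlases}

We use two elementary facts. A morphism to a product is an immersion if one of its components is, by the usual graph argument. A proper immersion is a closed immersion.

\begin{lemma}\label{lem:atlas}
After shrinking $Y$, there are numbers $0<s_0<1<c$, open sets $X_1,\dots,X_N\subset X$, and closed immersions $j_i\colon X_i\to D_Y(cR_i)$ over $Y$, such that the sets $j_i^{-1}(\oD_Y(s_0R_i))$ cover $X$.
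\end{lemma}

\begin{proof}
Let $x\in f^{-1}(y)$. Choose a closed immersion $\psi$ of an open neighbourhood of $x$ into an open set $\Omega\subset\A^n$. By the definition of the topology, $\psi(x)$ has a neighbourhood $\Omega'\subset\Omega$ defined by finitely many strict inequalities $|P_i|<p_i$ and $|Q_j|>q_j$. We may assume that $p_i,q_j>0$ and that the coordinates are among the $P_i$.

The functions $P_i$ and $Q_j^{-1}$ define an immersion of $\Omega'$ into the open polydisc of polyradius $R'=(p_i,q_j^{-1})$ over $\cM(A)$. It is proper, because the preimage of a smaller closed polydisc is a Laurent domain. Together with $f$, we obtain a closed immersion $\psi^{-1}(\Omega')\to D_Y(R')$.

As $f^{-1}(y)$ is compact, it is covered by the preimages of $D_Y(s_0^2R'_i)$ under finitely many such maps, for some $s_0<1$. Since $f$ is closed, these sets cover $X$ after shrinking $Y$. Put $R_i=s_0R_i'$ and $c=1/s_0$.
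\end{proof}

For a non-empty subset $I\subset\{1,\dots,N\}$, put
\[X_I=\bigcap_{i\in I}X_i,\qquad R_I=(R_i)_{i\in I},\qquad E_I=D_Y(cR_I).\]
The induced map $j_I\colon X_I\to E_I$ is an immersion. The preimage of a compact set is closed in a finite intersection of compact subsets of the Hausdorff space $X$. So $j_I$ is proper, and hence a closed immersion. For $\tau\le1$, the set
\[X_I[\tau]=j_I^{-1}(\oD_Y(\tau R_I))=\bigcap_{i\in I}X_i[\tau]\]
is proper over $Y$, and is therefore closed in $X$. For $I\subset J$ we write $p_{IJ}\colon E_J\to E_I$ for the projection.

\subsection{Systems of sheaves}

\begin{definition}
A \emph{system} $\cG$ consists of coherent sheaves $\cG_I$ on $E_I$ and transitive $\cO_{E_I}$-linear maps $\cG_I\to p_{IJ*}\cG_J$ for $I\subset J$. The system $\cO[I]$ has component $\cO_{E_J}$ if $J\supset I$, and $0$ otherwise. A system is \emph{free} if it is a finite direct sum of systems of this form.
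\end{definition}

Kernels of maps of systems are formed componentwise, and exactness is understood componentwise. A map $\cO[I]\to\cG$ is the same as a global section of $\cG_I$. The sheaves $j_{I*}(\cF|_{X_I})$ form a system, which we again call $\cF$.

By Theorem A, finitely many sections generate $\cG_I$ along $\oD_y(R_I)$, and hence on a neighbourhood. So every system is a quotient of a free one, after shrinking $Y$ and decreasing $c>1$. Doing this finitely many times, we obtain an exact sequence of systems
\begin{equation}\label{eq:resolution}
0\to\cN\to\cL^{-N-1}\to\dots\to\cL^0\to\cF\to0
\end{equation}
in which every $\cL^k$ is free.

Let $\pi_I\colon\oD_Y(\tau R_I)\to Y$ be the projection, for $\tau\le1$. Let $\rho\in\R^k_{>0}$, and write $\mathrm{pr}$ for projections along $\A^k$. A system has two alternating \v Cech complexes, with terms
\begin{align*}
\cC^p_\tau(\cG)&=\bigoplus_{|I|=p+1}\pi_{I*}\bigl(\cG_I|_{\oD_Y(\tau R_I)}\bigr),\\
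C^p_{\tau,\rho}(\cG)&=\bigoplus_{|I|=p+1}\Gamma\bigl(\oD_y(\tau R_I,\rho),\mathrm{pr}^*\cG_I\bigr).
\end{align*}
Both lie in degrees $0,\dots,N-1$. The first is a complex of $\cO_Y$-modules. As $\pi_I$ is a proper continuous map, its stalk at $z$ has terms $\bigoplus_I\Gamma(\oD_z(\tau R_I),\cG_I)$. We write $\cC_\tau(\cL)$ and $C_{\tau,\rho}(\cL)$ for the total complexes attached to $\cL^{-N-1}\to\dots\to\cL^0$.

\begin{lemma}\label{lem:cech}
Let $s_0\le\tau\le1$ and $q\ge-1$.
\begin{enumerate}
\item The complex $\cC_\tau(\cF)$ represents $Rf_*\cF$, and $H^q(\cC_\tau(\cL))\cong R^qf_*\cF$.
\item We have $H^q(C_{\tau,\rho}(\cL))\cong H^q(Z_\rho,\mathrm{pr}^*\cF)$, where $Z_\rho=\oD_{f^{-1}(y)}(\rho)\subset X\times\A^k$.
\end{enumerate}
These identifications commute with restriction in $\tau$.
\end{lemma}

\begin{proof}
Both \v Cech functors are exact, by Theorem B and Lemma \ref{lem:flatproj}. Apply them to \eqref{eq:resolution}. The complex of $\cN$, shifted by $N+1$, lies in degrees $\le-2$. So the complexes of $\cL$ and of $\cF$ have the same cohomology in degrees $\ge-1$.

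The finite closed cover of $X$ by the $X_i[\tau]$ gives a \v Cech resolution of $\cF$ by the sheaves $\cF|_{X_I[\tau]}$, extended by zero. By topological proper base change, the $n$-th direct image of such a sheaf has stalk $H^n(\oD_z(\tau R_I),\cF_I)$ at $z$. This vanishes for $n>0$ by Theorem B, which proves (1).

Likewise, the preimages of the $X_i[\tau]$ form a finite closed cover of $Z_\rho$. The cohomology of $\mathrm{pr}^*\cF$ on the intersection indexed by $I$ is that of $\mathrm{pr}^*\cF_I$ on $\oD_y(\tau R_I,\rho)$. It vanishes in positive degrees, which proves (2).
\end{proof}

\subsection{The scale of a coherent sheaf}

Each term of $\cC_\tau(\cL)$ is a finite sum of sheaves of functions on relative polydiscs $\oD_Y(\tau R_J)$. Every non-zero entry of its differential has the form
\[g\mapsto v\cdot p_{IJ}^*g,\qquad I\subset J,\quad v\in\cO(E_J),\]
with $v$ independent of $\tau$. By Lemma \ref{lem:series} and Theorem B, the germ of $v$ along $\oD_y(R_J)$ lifts to a series $\tilde v\in\cB(V)\gen{\lambda R_J}$ for some $\lambda>1$. For every $\tau\le1$, multiplication by $\tilde v$ is a bounded map $\cB(V)\gen{\tau R_I}\to\cB(V)\gen{\tau R_J}$.

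Two lifts differ by a finite sum of series multiplied by elements of $\fa$. So the class of this map in $\bM$ depends only on $v$. The construction respects sums and compositions. Replacing each summand of $\cC_\tau(\cL)$ by the corresponding $\gen{\tau R_J}$, we therefore obtain a scale $P$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $s_0<s<t<r<1$. Under Lemma \ref{lem:kernel}, composing a matrix with $g\mapsto v\cdot p_{IJ}^*g$ corresponds to applying the same operation to its kernel. Hence
\[P(\tau,\rho)\cong C_{\tau,\rho}(\cL),\]
compatibly with restriction in $\tau$. By Lemma \ref{lem:cech}(2), the scale $P$ is stationary.

Lemma \ref{lem:series} applies at every point of $U$, and by Theorem B we may divide by $\fa$. Thus summing a series and expanding a function define chain maps
\begin{equation}\label{eq:interlace}
\cE(P_r)\to\cC_t(\cL)\to\cE(P_t)\to\cE(P_s)\to\cC_{s_0}(\cL)
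\end{equation}
near $y$. The composites $\cE(P_r)\to\cE(P_t)$ and $\cC_t(\cL)\to\cC_{s_0}(\cL)$ are the restrictions. By Lemma \ref{lem:cech}(1), we get a realisation of $P$ with $\Phi=\cE$ and $H^q=R^qf_*\cF$. The same lemma shows that $R^qf_*\cF=0$ for $q\ge N$.

Proposition \ref{prop:ses} now gives exact sequences
\[0\to R^qf_*\cF\to H^q(\cE(K))\to R^{q+1}f_*\cF\to0\qquad(0\le q<N)\]
on a neighbourhood of $y$. By Lemma \ref{lem:finite}, the complex $\cE(K)$ is homotopy equivalent near $y$ to a complex of finite free $\cO_Y$-modules. Since $\cO_Y$ is coherent, so are the middle terms. By descending induction on $q$, each $R^qf_*\cF$ is the kernel of a map of coherent sheaves near $y$.
\end{proof}

As a first consequence, we get Remmert's proper mapping theorem.

\begin{corollary}
The image of a closed analytic subspace $Z\subset X$ under a proper morphism $f\colon X\to Y$ is a closed analytic subset of $Y$.
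\end{corollary}

\begin{proof}
It is the support of the coherent sheaf $f_*\cO_Z$.
\end{proof}

\section{Base change and semicontinuity}\label{sec:base}

In this section, $f\colon X\to Y$ is proper and $\cF$ is coherent on $X$. We write $\cF_{X_y}$ for the pullback of $\cF$ to the $\cH(y)$-analytic space $X_y$. Passing to this fibre involves a completion, and we first show that the completion only extends scalars in cohomology.

\begin{proposition}\label{prop:fibre}
For all $y\in Y$ and $q\ge0$, the natural map
\[H^q(f^{-1}(y),\cF/\fm_y\cF)\otimes_{\kappa(y)}\cH(y)\to H^q(X_y,\cF_{X_y})\]
is an isomorphism.
\end{proposition}

\begin{proof}
Replace $Y$ by the closed subspace defined near $y$ by generators of $\fm_y$, and pull back $X$ and $\cF$. This changes neither side, so we may assume that $\cO_{Y,y}=\kappa(y)$. Take $\cL$, $P$ and $K$ as in Section \ref{sec:direct}. We compare two realisations of $P$.

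The first is obtained from \eqref{eq:interlace} by taking stalks and extending scalars:
\[\Phi_1(\Lambda)=\cE(\Lambda)_y\otimes_{\kappa(y)}\cH(y),\qquad H_1^q=H^q(f^{-1}(y),\cF)\otimes_{\kappa(y)}\cH(y).\]
For the second, evaluation of matrices at $y$ gives an additive functor on $\bM$, and we put
\[\Phi_2(\Lambda)=\ell^1(\Lambda,\cH(y)),\qquad H_2^q=H^q(X_y,\cF_{X_y}).\]
The atlas of $X$ induces one of $X_y$. By Proposition \ref{prop:flatfibre}, the sequence \eqref{eq:resolution} stays exact after pullback to the fibres over $y$. So Lemma \ref{lem:cech}(1) and \eqref{eq:interlace} apply over the base ring $\cH(y)$, and they make $(\Phi_2,H_2^\bullet)$ a realisation.

Evaluating coefficients at $y$ gives a transformation $\Phi_1\to\Phi_2$. Under \eqref{eq:interlace} it corresponds to restricting functions to the fibre, so it is compatible with the natural maps $H_1^q\to H_2^q$. It is an isomorphism on finite weighted sets. By Lemma \ref{lem:finite}, the map $\Phi_1K\to\Phi_2K$ is therefore a quasi-isomorphism.

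Both $H_1^q$ and $H_2^q$ vanish for $q\ge N$. The natural exact sequences of Proposition \ref{prop:ses} now give the claim by descending induction.
\end{proof}

\begin{theorem}\label{thm:base}
Suppose that $\cF$ is flat over $Y$. Then each $y\in Y$ has an open neighbourhood $Y'$ on which $Rf_*\cF$ is quasi-isomorphic to a bounded complex $L$ of finite free modules in non-negative degrees. For every $z\in Y'$, the base change map is an isomorphism
\[H^q\bigl(L_z\otimes_{\cO_{Y,z}}\cH(z)\bigr)\cong H^q(X_z,\cF_{X_z}).\]
We may arrange that the differentials of $L$ vanish at $y$.
\end{theorem}

\begin{proof}
Near $y$, represent $Rf_*\cF$ by $\cC=\cC_t(\cF)$. Let $z$ be a point of this neighbourhood. On finitely generated $\cO_{Y,z}$-modules, the functor
\[M\mapsto\Gamma(\oD_z(tR_I),\cF_I\otimes M)\]
is exact, by flatness and Theorem B. A finite presentation of $M$ identifies it with $\Gamma(\oD_z(tR_I),\cF_I)\otimes M$. Hence the terms of $\cC_z$ are flat, and $\cC_z\otimes\kappa(z)$ is the \v Cech complex computing $H^\bullet(f^{-1}(z),\cF/\fm_z\cF)$. By Proposition \ref{prop:fibre}, the complex $\cC_z\otimes\cH(z)$ computes $H^\bullet(X_z,\cF_{X_z})$.

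The cohomology of $\cC_y$ is finitely generated by Theorem \ref{thm:main}. By \cite[\S5, Lemma 1]{Mum}, there is a quasi-isomorphism $L_y\to\cC_y$, with $L_y$ finite free in degrees $0,\dots,N-1$. After cancelling invertible entries, its differentials vanish at $y$.

This map extends to a chain map $L\to\cC$ near $y$. The cone has coherent cohomology vanishing at $y$, so it is acyclic on some neighbourhood $Y'$. It is bounded and has flat stalks, so it stays acyclic after tensoring with $\cH(z)$.
\end{proof}

\begin{corollary}\label{cor:semicont}
Suppose that $\cF$ is flat over $Y$, and put $h^q(z)=\dim_{\cH(z)}H^q(X_z,\cF_{X_z})$.
\begin{enumerate}
\item The sets $\{z:h^q(z)\ge k\}$ are closed analytic subsets of $Y$.
\item The function $\sum_q(-1)^qh^q$ is locally constant.
\item Suppose either that $h^{q-1}(y)=h^{q+1}(y)=0$, or that $Y$ is reduced and $h^q$ is constant near $y$. Then $R^qf_*\cF$ is free near $y$, and $(R^qf_*\cF)_z\otimes\cH(z)\cong H^q(X_z,\cF_{X_z})$ for all $z$ near $y$.
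\end{enumerate}
\end{corollary}

\begin{proof}
Take $L$ as in Theorem \ref{thm:base}, with differentials vanishing at $y$. Then
\[h^q(z)=\rk L^q-\rk d^q(z)-\rk d^{q-1}(z).\]
This gives (2), and it shows that the sets in (1) are defined by minors of $d^q\oplus d^{q-1}$. In the first case of (3) we have $L^{q-1}=L^{q+1}=0$. In the second, $d^q$ and $d^{q-1}$ vanish at every point near $y$, so they are zero by Theorem \ref{thm:found}\ref{it:null}. Either way $R^qf_*\cF=L^q$ near $y$, compatibly with base change.
\end{proof}

\section{Applications to analytic spaces over the integers}

\subsection{Compact analytic spaces}

We begin with an example showing that compact analytic spaces over $\Z$ need not come from schemes. It is Kato's construction \cite{Kat}, which for suitable data makes sense over $\Z$.

\begin{example}\label{ex:Kato}
Blow up the origin of the affine plane over $\Z$, and then the origin of the chart $(z,w)\mapsto(z,zw)$. Let $\pi\colon B\to\A^2$ be the analytification. There is an affine chart $e\colon\A^2\to B$ with $\pi e(z,w)=(zw,zw^2)$. Put $\nu=\max(|z|,|w|)$ and $\Sigma=\{1/3<\nu<1/2\}$. We have $\nu\circ\pi e\le\nu^2$ wherever $\nu\le1$. So the open set
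\[W=\pi^{-1}\{\nu<1/2\}\setminus e(\{\nu\le1/3\})\]
contains two disjoint copies $\pi^{-1}(\Sigma)$ and $e(\Sigma)$ of $\Sigma$. Let $X$ be obtained by identifying them.

The graph of the identification is closed in $W\times W$, so $X$ is Hausdorff. It is the image of the compact set $\pi^{-1}\{\nu\le2/5\}\setminus e(\{\nu<2/5\})$, so it is compact. Its complex fibre is a surface with a global spherical shell. That surface has first Betti number one, and is therefore not algebraic.
\end{example}

\begin{theorem}\label{thm:global}
Let $A$ be the ring of integers of a number field, $X$ a compact Hausdorff $A$-analytic space, and $\cF$ a coherent sheaf on $X$. Then $H^q(X,\cF)$ is a finitely generated $A$-module. For every $b\in\cM(A)$ such that $\cH(b)$ has characteristic zero, we have
\[H^q(X,\cF)\otimes_A\cH(b)\cong H^q(X_b,\cF_{X_b}).\]
If $\cF$ is flat over $\cM(A)$, then for every $b$ there is an exact sequence
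\[0\to H^q(X,\cF)\otimes_A\cH(b)\to H^q(X_b,\cF_{X_b})\to\Tor_1^A(H^{q+1}(X,\cF),\cH(b))\to0.\]
\end{theorem}

\begin{proof}
By \cite[Section 3.1]{Poi10}, we have $\cO(\cM(A))=A$. Moreover, $\cO_b$ is a field if $\cH(b)$ has characteristic zero, and otherwise it is the completion of $A$ at a maximal ideal.

The structure map $f\colon X\to\cM(A)$ is proper, so $R^qf_*\cF$ is coherent. By Theorem B and the Leray spectral sequence, its module of global sections is $H^q(X,\cF)$. By Theorem A, the sheaf has a global finite presentation, which stays exact on global sections. Hence $H^q(X,\cF)$ is finitely generated, and $(R^qf_*\cF)_b=H^q(X,\cF)\otimes_A\cO_b$.

The second claim is now Proposition \ref{prop:fibre} with $\fm_b=0$. The third follows from Theorem \ref{thm:base} and the universal coefficient theorem over $\cO_b$, which is flat over $A$.
\end{proof}

For $A=\Z$, the fibre of $X$ over the usual absolute value is the quotient of a complex space $X(\C)$ by conjugation. Coherent cohomology on $X(\C)$ is obtained from that on the fibre by extending scalars from $\R$ to $\C$. Let $X_p$ be the fibre over the $p$-adic absolute value. Theorem \ref{thm:global} lets us transfer results from $X_p$ to $X(\C)$.

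\begin{corollary}\label{cor:frolicher}
Let $X$ be a compact Hausdorff $\Z$-analytic space. Suppose that $X(\C)$ is smooth, and that $X_p$ is smooth for some prime $p$. Then they have the same Hodge numbers, and the Fr\"olicher spectral sequence of $X(\C)$ degenerates at $E_1$.
\end{corollary}

\begin{proof}
We first recall the de Rham complex of $X$. For a germ $g$ on $\A^n$, let $\partial_ig$ be the coefficient of $S_i$ in $g(T+S)$. It is analytic by Lemma \ref{lem:series}. On each fibre over $\cM(\Z)$ it is the usual derivative, so the usual rules of calculus hold. In a chart, let $\Omega_X^\bullet$ be the quotient of $\Omega^\bullet_{\A^n}$ by the differential ideal generated by the equations of $X$. These complexes glue by the chain rule. The terms are coherent, and they pull back to the sheaves of forms on the fibres.

Let $E$ be the spectral sequence of abelian groups with $E_1^{i,j}=H^j(X,\Omega^i_X)$. Restriction maps $E\otimes\Q_p$ to the Hodge--de Rham spectral sequence of $X_p$, and $E\otimes\C$ to that of $X(\C)$. By Theorem \ref{thm:global}, both maps are isomorphisms on $E_1$, and hence on all later pages. In particular, the Hodge numbers agree.

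The nested covers from Lemma \ref{lem:atlas}, with radii chosen in $p^{\Q}$, show that $X_p$ corresponds to a proper rigid space over $\Q_p$. Its spectral sequence degenerates by Scholze's theorem \cite[Corollary 1.8]{Sch}. So $E\otimes\Q$ degenerates, and therefore so does $E\otimes\C$.
\end{proof}

For instance, the Iwasawa manifold carries a holomorphic $1$-form that is not closed. It is therefore not the complex fibre of any compact Hausdorff $\Z$-analytic space with a smooth $p$-adic fibre.

\subsection{Projectivity and the universal Mumford curve}

We now show that a projective embedding of a single fibre spreads to a neighbourhood, provided that the line bundle extends. The given fibre may be non-Archimedean and the nearby ones complex.

\begin{theorem}\label{thm:ample}
Let $f\colon X\to Y$ be proper and flat, and let $\cL$ be a line bundle on $X$. Suppose that $\cL_{X_y}$ is very ample and that $H^1(X_y,\cL_{X_y})=0$. Then $f_*\cL$ is free on an open neighbourhood $Y'$ of $y$, and a basis defines a closed immersion $f^{-1}(Y')\to Y'\times\PP^n$.
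\end{theorem}

\begin{proof}
By Corollary \ref{cor:semicont}(3), we may assume that $f_*\cL$ has a basis which restricts to a basis of $H^0(X_y,\cL_{X_y})$. These sections have no common zero on $f^{-1}(y)$. Since $f$ is closed, they have no common zero at all after shrinking $Y$. We obtain a proper morphism $\varphi\colon X\to Y\times\PP^n$ whose fibre over $y$ is a closed immersion. The projection $Y\times\PP^n\to Y$ is closed. So it suffices to show that $\varphi$ is a closed immersion over a neighbourhood of each point $z$ above $y$.

This is clear if $z\notin\varphi(X)$. Otherwise $\varphi^{-1}(z)$ is a single point $x$, and the analytic fibre of $\varphi$ over $z$ is $\cM(\cH(z))$. By Theorem \ref{thm:main}, the ring $\cO_x=(\varphi_*\cO_X)_z$ is finite over $\cO_z$. Proposition \ref{prop:fibre} gives
\[(\cO_x/\fm_z\cO_x)\otimes_{\kappa(z)}\cH(z)\cong\cH(z).\]
By Nakayama's lemma, $\cO_z\to\cO_x$ is surjective.

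The coordinates of a chart at $x$ are therefore pullbacks of functions defined near $z$. So the immersion given by that chart factors through $\varphi$ near $x$, and $\varphi$ is an immersion on a neighbourhood of $x$. By properness, this neighbourhood contains $\varphi^{-1}(W)$ for some open $W\ni z$. Then $\varphi^{-1}(W)\to W$ is a proper immersion, as required.
\end{proof}

If $X_y$ is projective and $\cL_{X_y}$ is ample, the hypotheses hold for a high power of $\cL$, by GAGA and Serre vanishing over $\cH(y)$.

We recall the following from the introduction of \cite{PT}. For $g\ge2$, the Schottky space $\mathcal S_g$ is an open subset of $\A^{3g-3}$ over $\Z$. The universal Mumford curve $f\colon\cC_g\to\mathcal S_g$ is proper, and its fibres are smooth projective curves of genus $g$. It is the quotient of an open subset of $\mathcal S_g\times\PP^1$ by the universal Schottky group, and the quotient map is a local isomorphism. The relative cotangent bundle of $\PP^1$ thus descends to a line bundle $\omega$ on $\cC_g$, which restricts to the canonical bundle on each fibre.

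\begin{corollary}
Let $g\ge2$. The sheaves $f_*\omega$ and $f_*\omega^{\otimes3}$ are locally free of ranks $g$ and $5g-5$, and their formation commutes with passage to every fibre. The tricanonical map
\[\cC_g\to\PP(f_*\omega^{\otimes3})\]
is a closed immersion over $\mathcal S_g$.
\end{corollary}

\begin{proof}
The morphism $f$ is flat by Lemma \ref{lem:flatproj}, and $\mathcal S_g$ is reduced. On every fibre we have $h^0(\omega)=g$ and $h^0(\omega^{\otimes3})=5g-5$. Moreover, $\omega^{\otimes3}$ is very ample there and has vanishing $H^1$. Now apply Corollary \ref{cor:semicont}(3) and Theorem \ref{thm:ample}.
\end{proof}

\end{document}
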